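# Second derivatives of total variation minimizers: Brezis's question and the critical dimension seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ minimize $\int_\Omega|Du|+\frac12\int_\Omega|u-f|^2$ in a smooth bounded domain of $\mathbb R^n$. For $n=1$ and smooth $f$, the derivative $u'$ has bounded variation, and Brezis asked whether this persists in higher dimension. We prove that it does for $n\le7$, up to the boundary. More precisely, the class of Lipschitz functions with gradient in $BV$ is preserved by $f\mapsto u$ if and only if $n\le 7$. For smooth data and $n\le7$, we show that $u$ is locally a function of one smooth coordinate and that $\nabla u\in SBV$. We also prove, in every dimension, that $|D^su|\le|D^sf|$ as measures and that $W^{1,p}$ regularity is inherited locally.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$, $n\ge2$, is a bounded connected open set with $C^\infty$ boundary. For $f\in L^2(\Omega)$, let $u=Tf$ be the minimizer of the Rudin–Osher–Fatemi functional [ROF]
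$$\int_\Omega|Du|+\frac12\int_\Omega|u-f|^2\,dx .$$
For $V$ open, $|D^2u|(V)\in[0,\infty]$ denotes the total variation of $\nabla u$ in $V$.

### Previous results

Caselles, Chambolle and Novaga proved that the jumps of $u$ are controlled by those of $f$ [CCN1]; see also [CŁ]. They also proved that Hölder and Lipschitz continuity are inherited locally when $n\le7$ [CCN2]. Mercier [Me] obtained continuity results in all dimensions.

Porretta [P] proved local and global Lipschitz estimates in all dimensions and all smooth domains, and $W^{1,p}$ estimates for $p\ge2$ in convex domains. Łasica and Rybka [ŁR] obtained $W^{1,1}$ regularity and a global bound on the singular part $D^su$, again in convex domains.

These results concern at most one derivative. For $n=1$ more is known. By work of Brezis [B1] and Sznigir [Sz], $u'\in BV$ when $f$ is smooth. This is optimal, because $u'$ may jump at the edge of a flat zone. Brezis asked whether $\nabla u\in BV$ in higher dimension ([B1]; see also his list of open problems [B2]). The one-dimensional proof uses a duality argument which, as noted in [P], does not seem to extend. To my knowledge the question has been open for every $n\ge2$.

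### New results

Let
$$X(\Omega)=\{f\in W^{1,\infty}(\Omega):\ \nabla f\in BV(\Omega;\mathbb R^n)\}.$$

**Theorem 1.** *The map $T$ sends $X(\Omega)$ into itself if and only if $n\le7$. More precisely:*

*(a) If $n\le7$, $f\in X(\Omega)$ and $\|\nabla f\|_\infty\le M$, then*
$$|D^2u|(\Omega)\le C(\Omega,M)\,\bigl(1+|D^2f|(\Omega)\bigr).$$

*(b) If $n\ge8$, then for every $\Omega$ there is $f\in C^1(\overline\Omega)\cap W^{2,1}(\Omega)$ such that $\nabla u\notin BV_{\rm loc}(\Omega)$.*

Part (a) answers Brezis's question for $2\le n\le7$, under a hypothesis much weaker than smoothness. For smooth data we can describe the minimizer.

**Theorem 2.** *Let $n\le7$ and $f\in C^\infty(\overline\Omega)$. Near every point of $\overline\Omega$ we can write $u=U\circ s$, where $s$ is smooth with $\nabla s\ne0$, and $U$ is a nondecreasing Lipschitz function of one variable that agrees with a smooth function on $\operatorname{spt}U'$. Consequently:*

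1. *$D^2u$ has no Cantor part, and its absolutely continuous part is bounded.*
2. *There is an open set $\mathcal R\subset\Omega$ on which $u$ is smooth with $\nabla u\neq0$, and $\nabla u=0$ a.e. outside $\mathcal R$.*
3. *$\nabla u$ jumps only across countably many smooth hypersurfaces, and $u$ is locally constant on one side of each.*

The last result shows that second-order regularity is a global phenomenon, whereas first-order regularity is local.

**Theorem 3.** *Let $n\ge2$ be arbitrary.*

*(a) There is $f\in C^1(\overline\Omega)$ which vanishes in a ball $B\Subset\Omega$ and for which $\nabla u\notin BV(B)$.*

*(b) Let $f\in L^2(\Omega)$ and let $V\subset\Omega$ be open. If $f\in BV(V)$, then $|D^su|\le|D^sf|$ as measures on $V$. If $f\in W^{1,p}(V)$ with $1\le p<\infty$, then $u\in W^{1,p}_{\rm loc}(V)$.*

Part (b) gives the localization of Sobolev estimates left open in [P]. For the total variation, it also answers the question on the singular part recorded as open in [GŁ].

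The datum in Theorem 1(b) is not smooth. Whether $\nabla u\in BV$ for $C^\infty$ data when $n\ge8$ is not decided here.

**Method.** The gap between two nearby level surfaces of $u$ is a positive solution of a linear elliptic equation on the whole surface. After normalization, this solution depends in a Lipschitz way on the coefficients, measured in $L^1$. This holds even when the operator has a kernel. Summing over consecutive gaps bounds the variation of $\nabla u$. For $n\ge8$ the underlying Harnack inequality degenerates near a singular minimizing cone, and this yields the counterexample.

## 2. Known facts

For $E\subset\Omega$, set
$$\mathcal F_t(E)=P(E;\Omega)+\int_E(t-f)\,dx,$$
and let $\Gamma(E)\subset\overline\Omega$ be the closure of $\Omega\cap\partial^*E$. Sets of finite perimeter are identified up to null sets. Fix $\alpha=1/4$.

**(F1)** $T$ commutes with adding constants and is nonexpansive in $L^2$ and $L^\infty$ [ACM]. If $f$ is Lipschitz on $\overline\Omega$, so is $Tf$ [P, Theorem 1.2].

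**(F2)** For every $t$, the sets $\{u>t\}$ and $\{u\ge t\}$ are the smallest and the largest minimizers of $\mathcal F_t$ [CCN1]. In particular, if $u$ is continuous, then $u=t$ on $\Gamma(E)$ for every minimizer $E$ of $\mathcal F_t$.

**(F3)** A Lipschitz function $u$ equals $Tf$ if and only if there is a measurable field $\sigma$ with $|\sigma|\le1$, $\sigma\cdot\nabla u=|\nabla u|$ a.e., and $\int_\Omega\sigma\cdot\nabla\zeta+(u-f)\zeta=0$ for all $\zeta\in C^\infty(\overline\Omega)$ [ACM].

**(F4)** If $|t-f|\le\Lambda$, a minimizer $E$ of $\mathcal F_t$ satisfies $P(E;\Omega)\le P(E';\Omega)+\Lambda|E\triangle E'|$ for all $E'\subset\Omega$. We use the standard theory of such $\Lambda$-minimizers; see [Ma, Part III] in the interior and [GJ, Gr, DM] at the boundary.

Call $x\in\Gamma(E)$ *regular* if, near $x$, the set $\Gamma(E)$ is a $C^{1,1/2}$ hypersurface with $E$ on one side, with boundary $\Gamma(E)\cap\partial\Omega$, and meeting $\partial\Omega$ orthogonally.

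- If $n\le7$, every point of $\Gamma(E)$ is regular. In any dimension, an interior point is regular if some tangent cone there is a half-space.
- $P(E;\Omega\cap B_r(x))\le Cr^{n-1}$.
- The $\Lambda$-minimizers form a compact subset of $L^1$. If $E_j\to E$, then $\Gamma(E_j)\to\Gamma(E)$ in the Hausdorff sense. Near a regular point of $\Gamma(E)$, the sets $\Gamma(E_j)$ are eventually single graphs converging in $C^{1,\alpha}$, with $E_j$ on the same side as $E$.

For a fixed smooth $f$, Schauder theory upgrades this regularity and convergence to $C^\infty$.

## 3. A linear stability lemma

Let $S$ be a smooth compact connected Riemannian manifold, possibly with boundary. Consider symmetric forms on $H^1(S)$,
$$B(\psi,\zeta)=\int_S a\nabla\psi\cdot\nabla\zeta+b\cdot\nabla(\psi\zeta)+c\,\psi\zeta, \tag{3.1}$$
with $a\ge\kappa^{-1}I$ and $\|a\|_{C^\alpha},\|b\|_{C^\alpha},\|c\|_{\infty}\le\kappa$. Put
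$$d(B,B')=\|a-a'\|_{L^1}+\|b-b'\|_{L^1}+\|c-c'\|_{L^1}.$$
In this section $C=C(S,\kappa)$. We use two classical estimates.

**(S)** If $B(\psi,\zeta)=\int g\zeta$ for all $\zeta\in H^1(S)$, then $\|\psi\|_{C^{1,\alpha}}\le C(\|\psi\|_{L^2}+\|g\|_\infty)$. This is the Schauder estimate for the conormal problem [Li].

**(H)** If $\psi\ge0$ and $B(\psi,\zeta)\ge0$ for all $\zeta\ge0$, then $\int\psi\le C\inf\psi$. This is the weak Harnack inequality [GT, Theorem 8.18], applied after even reflection in boundary charts. Its local version gives the strong maximum principle up to $\partial S$.

**Lemma 3.1.** *Suppose that $v\ge0$, $\int v=1$, $\mu\ge0$, and $B(v,\zeta)=\mu\int\zeta$ for all $\zeta\in H^1(S)$. Then*
$$\mu+\|v\|_{C^{1,\alpha}}+\|1/v\|_\infty\le C. \tag{3.2}$$
*If $(B',v',\mu')$ is another such triple, then*
$$|\mu-\mu'|+\|v-v'\|_{L^1}\le C\,d(B,B'). \tag{3.3}$$

*Proof.* Taking $\zeta=1$ gives $\mu\le C\|v\|_{C^1}$. By (S) and interpolation,
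$$\|v\|_{C^{1,\alpha}}\le C\|v\|_{C^1}\le\tfrac12\|v\|_{C^{1,\alpha}}+C\|v\|_{L^1}.$$
Together with (H), this proves (3.2).

By symmetry, $\mu-\mu'=(B-B')(v,v')$. This bounds the first term in (3.3).

Next we show that $B$ is coercive on $Z=\{\zeta\in H^1(S):\int\zeta=0\}$. Write $\zeta=v\eta$. The ground state identity gives
$$B(\zeta,\zeta)=\int v^2a\nabla\eta\cdot\nabla\eta+B(v,v\eta^2)=\int v^2a\nabla\eta\cdot\nabla\eta+\mu\int v\eta^2 .$$
Since $\int v\eta=0$, Poincaré's inequality and (3.2) yield $B(\zeta,\zeta)\ge C^{-1}\|\zeta\|_{H^1}^2$.

Let $g=\operatorname{sign}(v-v')$. By Lax–Milgram there is $\zeta\in Z$ with $\|\zeta\|_{H^1}\le C$ and $B(\zeta,\eta)=\int g\eta$ for all $\eta\in Z$. Also $B(\zeta,v)=\mu\int\zeta=0$. Hence
$$B(\zeta,\eta)=\int\Bigl(g-\int gv\Bigr)\eta\qquad\text{for all }\eta\in H^1(S),$$
and (S) gives $\|\zeta\|_{C^1}\le C$. Finally, $v-v'\in Z$ and $B(v,\zeta)=B'(v',\zeta)=0$, so
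$$\int|v-v'|=B(v-v',\zeta)=(B'-B)(v',\zeta)\le C\,d(B,B').\qquad\square$$

## 4. Level surfaces near a given one

In this section $f_j\to f$ uniformly, with uniformly bounded Lipschitz constants. Let $u_j=Tf_j$ and $u=Tf$. Suppose that $t_j\to t_*$ and $\{u_j>t_j\}\to E$ in $L^1$. By lower semicontinuity, $E$ minimizes $\mathcal F_{t_*}$ for the datum $f$. We assume:

**(R)** Whenever $t_j'\to t_*$ and $E'$ is a subsequential $L^1$ limit of $\{u_j>t'_j\}$, all points of $\Gamma(E')$ are regular.

This is automatic for $n\le7$. Let $\Sigma$ be a connected component of $\Gamma(E)$.

### Coordinates

Choose a smooth vector field on $\overline\Omega$ that is tangent to $\partial\Omega$, transversal to $\Sigma$, and points into $E$ along $\Sigma$. The flow time from $\Sigma$ is a $C^1$ function near $\Sigma$. The zero set $S$ of a smooth $C^1$-approximation of this function is a smooth compact connected hypersurface. It meets each local flow line once, and $\partial S=S\cap\partial\Omega$.

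Flowing from $S$ gives smooth coordinates $(y,z)\in S\times\mathbb R$ on a neighbourhood of $\Sigma$ in $\overline\Omega$. After reparametrizing each flow line, Lebesgue measure is $dy\,dz$.

In these coordinates $\Sigma$ is the graph of some $\phi_*\in C^{1,1/2}(S)$, and $E$ lies above it. Put
$$N_\delta=\{|z-\phi_*(y)|\le\delta\},\qquad N_\delta^\circ=\Omega\cap\{|z-\phi_*(y)|<\delta\},$$
and fix $h>0$ so that the chart contains $N_{2h}$.

The area of a graph is $\int_SF(y,\phi,\nabla\phi)\,dy$, where $F(y,z,\xi)$ is the Euclidean length of the covector $dz-\xi$. Thus $F$ is smooth and $F_{\xi\xi}>0$. Write $DF$ and $D^2F$ for its derivatives in $(z,\xi)$.

Suppose the graph of $\phi$ is a boundary component of a minimizer of $\mathcal F_t$, and the minimizer lies above it. The first variation gives
$$\int_S DF(y,\phi,\nabla\phi)\cdot(\zeta,\nabla\zeta)+f(y,\phi)\,\zeta=t\int_S\zeta\qquad\text{for all }\zeta\in H^1(S). \tag{4.1}$$
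Let $\phi,\phi'$ solve (4.1) at levels $t,t'$, and put $\phi_\theta=\phi+\theta(\phi'-\phi)$. Subtracting the two equations gives
$$B(\phi'-\phi,\zeta)=(t'-t)\int_S\zeta, \tag{4.2}$$
where
$$B(\psi,\zeta)=\int_S\mathbf A(\psi,\nabla\psi)\cdot(\zeta,\nabla\zeta)+q\,\psi\zeta,$$
$$\mathbf A=\int_0^1D^2F(y,\phi_\theta,\nabla\phi_\theta)\,d\theta,\qquad q=\frac{f(y,\phi')-f(y,\phi)}{\phi'-\phi}.$$
We set $q=0$ where $\phi=\phi'$.

If $\phi$ and $\phi'$ are within distance $h$ of $\phi_*$ in $C^{1,\alpha}$, then $B$ has the form (3.1). The constant $\kappa$ depends only on the chart, on $\phi_*$, and on the Lipschitz bound for the datum. The same statements hold with $f_j$ in place of $f$.

**Lemma 4.1.** *For every $\varepsilon\in(0,h]$ there are $\delta\in(0,\varepsilon]$ and $j_0$ with the following property. Suppose that $j\ge j_0$ and that $\Gamma=\Gamma(\{u_j>t\})$ meets $N_\delta$. Then $|t-t_*|\le\varepsilon$, and only one component of $\Gamma$ meets $N_\delta$. This component is the graph of a function $\phi$ on all of $S$, with $\{u_j>t\}$ lying above it, and*
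$$\|\phi-\phi_*\|_{C^{1,\alpha}}\le\varepsilon,\qquad \{u_j>t\}\cap N_\delta=\{z>\phi\}\cap N_\delta\quad\text{a.e.}$$
*If $f_j=f$ is smooth, $C^{1,\alpha}$ may be replaced by $C^{2,\alpha}$.*

*Proof.* Suppose not. Along a subsequence, the conclusion then fails for some $\delta_j\to0$ and levels $t_j'$. We may assume that $t_j'\to t'$ and that $E_j'=\{u_j>t_j'\}\to E'$, a minimizer of $\mathcal F_{t'}$.

By (F4), $\Gamma(E')$ meets $\Sigma$. By (F2), evaluating $u$ at a common point gives $t'=t_*$. Hence $\Gamma(E')$ is regular by (R). The superlevel sets of each $u_j$ are nested, so $E'\subset E$ or $E\subset E'$.

At a point of $\Sigma\cap\Gamma(E')$, the blow-ups of $E$ and $E'$ are nested, so their inner normals agree. Near that point, $\Gamma(E')$ is therefore the graph of a function $\phi'$, with $E'$ above it. The difference $\phi'-\phi_*$ has one sign and solves (4.2) locally, with right-hand side zero. By the strong maximum principle, $\phi'=\phi_*$ near the point.

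Thus $\Sigma\cap\Gamma(E')$ is open and closed in $\Sigma$, and $E'=E$ in a neighbourhood of $\Sigma$. By (F4), in a smaller fixed neighbourhood of $\Sigma$ we have $E_j'=\{z>\phi_j\}$ for large $j$, with $\phi_j\to\phi_*$ in $C^{1,\alpha}$. The convergence is smooth if $f_j=f$ is smooth. This is a contradiction. $\square$

## 5. Proof of Theorem 1(a)

**Proposition 5.1.** *In the setting of Section 4, suppose that $f_j\in X(\Omega)$. Then there are $\delta>0$ and $C$ such that, for all large $j$,*
$$|D^2u_j|(N_\delta^\circ)\le C\bigl(1+|D^2f_j|(\Omega)\bigr).$$

*Proof.* Lemma 4.1 with $\varepsilon=h$ gives a number $\delta_1$. With $\varepsilon=\delta_1/2$ it gives $\delta<\delta_1$. Fix a large $j$ and write $u,f$ for $u_j,f_j$. The constants below depend neither on $j$ nor on the partition we choose.

*Step 1: interpolation between level surfaces.* Let $[m_-,m_+]=u(N_\delta)$. We may assume $m_-<m_+$. Choose levels
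$$m_-<\tau_0<\dots<\tau_k<m_+.$$
Since $N_\delta^\circ$ is connected, each $\Gamma(\{u>\tau_i\})$ meets $N_\delta$. We obtain solutions $\phi_i$ of (4.1) with $\|\phi_i-\phi_*\|_{C^{1,\alpha}}\le\delta_1/2$.

Within $N_{\delta_1}$ we have $u\ge\tau_i$ above the graph of $\phi_i$, $u\le\tau_i$ below it, and $u=\tau_i$ on it. Hence $\phi_0<\dots<\phi_k$. The usual difference quotient argument in (4.1) gives
$$\|\phi_i\|_{H^2(S)}\le C. \tag{5.1}$$

For $1\le i\le k$, define
$$\ell_i=\int_S(\phi_i-\phi_{i-1}),\qquad v_i=\frac{\phi_i-\phi_{i-1}}{\ell_i},\qquad \mu_i=\frac{\tau_i-\tau_{i-1}}{\ell_i},\qquad w_i=\frac{\mu_i}{v_i}.$$
Note that $\sum\ell_i\le C$. Let $B_i$, with coefficients $\mathbf A_i,q_i$, be the form in (4.2) for the pair $\phi_{i-1},\phi_i$. Lemma 3.1 applies to $(B_i,v_i,\mu_i)$ and gives
$$\|w_i\|_{C^1}\le C,\qquad\|\phi_i-\phi_{i-1}\|_{C^1}\le C\ell_i,\qquad\|w_{i+1}-w_i\|_{L^1}\le C\,d(B_i,B_{i+1}). \tag{5.2}$$

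Define a continuous function $\hat u$ on $N_h$ by
$$\hat u(y,z)=\tau_{i-1}+w_i(y)\bigl(z-\phi_{i-1}(y)\bigr)\qquad\text{for }\phi_{i-1}\le z\le\phi_i,$$
with $\hat u=\tau_0$ below $\phi_0$ and $\hat u=\tau_k$ above $\phi_k$. On $N_\delta$, the difference $|u-\hat u|$ is at most the mesh of the partition of $[m_-,m_+]$. By lower semicontinuity, it suffices to prove the required bound for $\hat u$.

*Step 2: the Hessian of $\hat u$.* In the $i$-th slab, $|\nabla\hat u|\le C$ and $0\le z-\phi_{i-1}\le C\ell_i$. Moreover,
$$|\nabla^2w_i|\le C(1+|\nabla^2v_i|),\qquad\ell_i\nabla^2v_i=\nabla^2\phi_i-\nabla^2\phi_{i-1}.$$
So in this slab
$$|\nabla^2\hat u|\le C\bigl(1+|\nabla^2\phi_{i-1}|+|\nabla^2\phi_i|\bigr).$$
Since $\nabla\hat u$ is bounded, this holds for the Euclidean Hessian as well as in the chart. By (5.1), the slab contributes at most $C\ell_i$.

The function $\hat u$ is continuous across the graph of $\phi_i$. The jump of $\nabla\hat u$ there is therefore $(w_{i+1}-w_i)\nabla(z-\phi_i)$, where we set $w_0=w_{k+1}=0$. Using (5.2), we get
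$$|D^2\hat u|(N_h^\circ)\le C+C\sum_{i=1}^{k-1}d(B_i,B_{i+1}). \tag{5.3}$$

*Step 3: summation.* By (5.2), $\|\mathbf A_{i+1}-\mathbf A_i\|_\infty\le C(\ell_i+\ell_{i+1})$. These terms have bounded sum.

The number $q_i(y)$ is the mean of $\partial_zf(y,\cdot)$ over $(\phi_{i-1}(y),\phi_i(y))$. These intervals are disjoint and ordered, so $\sum_i|q_{i+1}(y)-q_i(y)|$ is at most the essential variation of $\partial_zf(y,\cdot)$.

Now $\partial_zf$ is the scalar product of $\nabla f$ with a smooth vector field, so it belongs to $BV$. The slicing theorem [AFP, §3.11] gives
$$\sum_i\|q_{i+1}-q_i\|_{L^1(S)}\le|D_z\partial_zf|(N_h^\circ)\le C\bigl(1+|D^2f|(\Omega)\bigr).$$
Inserting these bounds in (5.3) completes the proof. $\square$

*Proof of Theorem 1(a).* Suppose the estimate fails for some $\Omega$ and $M$. Then there are $f_j\in X(\Omega)$ with mean zero and $\|\nabla f_j\|_\infty\le M$ such that
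$$|D^2u_j|(\Omega)\ge j^{n+1}\bigl(1+|D^2f_j|(\Omega)\bigr).$$
The left side is allowed to be infinite. Cover $\Omega$ by $Cj^n$ open balls of radius $1/j$. One of them, $B_{1/j}(x_j)$, satisfies
$$|D^2u_j|\bigl(\Omega\cap B_{1/j}(x_j)\bigr)\ge cj\bigl(1+|D^2f_j|(\Omega)\bigr). \tag{5.4}$$
In particular $\nabla u_j\not\equiv0$ there. By the coarea formula, some $\Gamma(\{u_j>t_j\})$ meets this ball.

Along a subsequence, $f_j\to f$ uniformly, $t_j\to t_*$, $\{u_j>t_j\}\to E$, and $x_j\to x_0\in\Gamma(E)$. Apply Proposition 5.1 to the component $\Sigma$ of $\Gamma(E)$ containing $x_0$. For large $j$ we have $\Omega\cap B_{1/j}(x_j)\subset N_\delta^\circ$, which contradicts (5.4). $\square$

*Remark.* The same proof works on flat tori. Even reflection preserves the class $X$, so Theorem 1(a) also holds on rectangular boxes.

## 6. Proof of Theorem 2

The assertion is trivial near a point where $u$ is locally constant. For any other $x_0\in\overline\Omega$, choose $t_j$ so that $\Gamma(\{u>t_j\})$ meets $B_{1/j}(x_0)$. Along a subsequence we are in the setting of Section 4, with $f_j=f$, $t_*=u(x_0)$ and $x_0\in\Sigma$. Now $\phi_*$ is smooth.

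*Step 1: a foliation by solutions.* We adapt the construction of constant mean curvature foliations near a stable surface, as in [BBN, Am].

Let $B_*$ be the second variation of $\mathcal F_{t_*}$ at $\phi_*$. It has the form (3.1) and is nonnegative. Suppose $B_*(\psi,\psi)=0$. Then also $B_*(|\psi|,|\psi|)=0$, so both $\psi$ and $|\psi|$ lie in the kernel of $B_*$. By (S) and (H),
$$B_*(\psi,\psi)=0\quad\Longrightarrow\quad\psi\equiv0\ \text{ or }\ \psi\text{ has a strict sign}. \tag{6.1}$$

Let $\mathbf n$ be the conormal of $\partial S$. Consider the map
$$(\phi,t)\mapsto\Bigl(-\operatorname{div}F_\xi+F_z+f(\cdot,\phi)-t,\ \ F_\xi\cdot\mathbf n|_{\partial S},\ \ \int_S(\phi-\phi_*)\Bigr)$$
from $C^{2,\alpha}(S)\times\mathbb R$ to $C^\alpha(S)\times C^{1,\alpha}(\partial S)\times\mathbb R$. It is smooth near $(\phi_*,t_*)$, and its derivative there is Fredholm of index zero.

An element $(\psi,\mu)$ of the kernel satisfies $B_*(\psi,\zeta)=\mu\int\zeta$ for all $\zeta$, and $\int\psi=0$. Taking $\zeta=\psi$ and using (6.1) gives $\psi=0$, and then $\mu=0$.

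By the inverse function theorem, the solutions of (4.1) near $(\phi_*,t_*)$ form a smooth curve $(\phi^s,\tau(s))$, parametrized by $s=\int(\phi^s-\phi_*)$. By elliptic regularity, $\phi^s(y)$ is smooth in $(y,s)$.

The function $v=\partial_s\phi^s|_{s=0}$ satisfies $\int v=1$ and $B_*(v,\zeta)=\mu\int\zeta$, where $\mu=\tau'(0)=B_*(v,v)\ge0$. Testing with the negative part $v^-$ gives $B_*(v^-,v^-)\le0$. By (6.1) and $\int v=1$, we get $v^-=0$. Then $v>0$ by (H).

Hence the graphs of $\phi^s$ foliate a neighbourhood of $\Sigma$. There, $s$ is a smooth function with $\nabla s\ne0$.

*Step 2: the normal form.* Apply Lemma 4.1 with the $C^{2,\alpha}$ norm and a small $\varepsilon$. Choose $r$ small, so that $W=\{|s|<r\}\subset N_\delta$.

For every $t$, the set $\{u>t\}\cap W$ is empty, or all of $W$, or of the form $\{s>s_t\}$ with $\tau(s_t)=t$. Therefore $u=U\circ s$ in $W$, with $U$ nondecreasing and Lipschitz. The points $s_t$ are dense in $K=\operatorname{spt}U'$, so $U=\tau$ on $K$.

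*Step 3: consequences.* We have $U'=\tau'\mathbf 1_K$ a.e. Since $K$ has no isolated points, $\tau'\ge0$ on $K$.

If $(s_1,s_2)$ is a gap of $K$ with both endpoints in $K$, then $\tau(s_1)=\tau(s_2)$. Such a gap cannot lie in $\{\tau'>0\}$. So $K$ meets each component $I_k$ of $\{\tau'>0\}\cap(-r,r)$ in a single, possibly empty, interval $J_k$, and
$$U'=\sum_k\tau'\,\mathbf 1_{J_k}\quad\text{a.e.}$$
Unless $I_k=(-r,r)$, the function $\tau'$ vanishes at an endpoint of $I_k$, so $\sup_{I_k}\tau'\le\int_{I_k}|\tau''|$. The series therefore converges in $BV$.

Thus $U''$ is the sum of a bounded function and summable Dirac masses at endpoints of the $J_k$. At each such mass, $U$ is locally constant on one side. On the interior of $J_k$, we have $U=\tau$ and $U'>0$. Assertions 1–3 follow from the compactness of $\overline\Omega$. $\square$

**Remark 6.1.** The dimension was used only through (R). So, for smooth $f$ in any dimension, the normal form holds at $x_0$ whenever $\{u>u(x_0)\}$ and $\{u\ge u(x_0)\}$ have regular boundaries. Note also that $U$ maps the complement of $\bigcup_k\operatorname{int}J_k$ to a null set.

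## 7. Proof of Theorem 1(b)

### 7.1. A perturbation lemma

Let $u_0=Tf_0$ with $f_0$ smooth. Let $\Sigma\Subset\Omega$ be a component of $\{u_0=t_0\}$ near which $u_0$ is smooth and $\nabla u_0\neq0$. On $\Sigma$, put
$$w=|\nabla u_0|,\qquad v=1/w,\qquad\nu=v\nabla u_0,\qquad L=-\Delta_\Sigma-|A|^2+\partial_\nu f_0,$$
where $A$ is the second fundamental form.

By (F3), the nearby level surfaces satisfy $H+f_0=t$, where $H=\operatorname{div}(\nabla u_0/|\nabla u_0|)$. Under a normal variation with speed $\psi$, the derivative of $H+f_0$ is $L\psi$. In particular,
$$Lv=1. \tag{7.1}$$

**Lemma 7.1.** *Suppose that $\psi\in C^\infty(\Sigma)$ satisfies*
$$\int_\Sigma w^2|\psi|=1,\qquad\int_\Sigma w|L\psi|\le\varepsilon. \tag{7.2}$$
*Then for every small neighbourhood $W$ of $\Sigma$ there are $\tilde u,\tilde f$ with the following properties. The differences $\tilde u-u_0$ and $\tilde f-f_0$ belong to $C_c^\infty(W)$ and have $C^1$ norm at most $\varepsilon$. In $W$ we have $\nabla\tilde u\ne0$ and $\tilde u-\operatorname{div}(\nabla\tilde u/|\nabla\tilde u|)=\tilde f$. Finally,*
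$$\int_W|\nabla^2\tilde u|\ge\frac13,\qquad\int_W|\nabla^2(\tilde f-f_0)|\le5\varepsilon .$$

*Proof.* The flow of $\nabla u_0/|\nabla u_0|^2$ gives coordinates $(y,z)$ with $y\in\Sigma$ and $z=u_0-t_0$. In them, $dx=(v(y)+O(z))\,dy\,dz$.

Put $\omega=w\psi$. Let $H(y,s,\lambda)$ be the mean curvature of the graph $z=s+\lambda\omega$ at the point over $y$, and set
$$R(y,s,\lambda)=t_0+s-H(y,s,\lambda)-f_0\bigl(y,s+\lambda\omega(y)\bigr).$$
Then $R$ is smooth, $R(y,s,0)=0$, and $R_\lambda(y,0,0)=-L\psi(y)$.

Choose an oscillating function $\gamma\in C_c^\infty(-1,1)$ with $\int|\gamma''|=1$ and $\|\gamma'\|_\infty$ small. In particular we require $|\gamma'\omega|\le\frac12$. For small $\delta$, put $\lambda(s)=\delta\gamma(s/\delta)$, and define $s=s(y,z)$ by
$$z=s+\lambda(s)\,\omega(y).$$
Set
$$\tilde u=t_0+s,\qquad\tilde f=f_0+R\bigl(y,s,\lambda(s)\bigr).$$
The equation for $\tilde u$ holds by the definition of $R$. Both perturbations are supported in $\{|z|<\delta\}$.

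Write $J=1+\lambda'(s)\omega\in[\frac12,\frac32]$, and let $\delta\to0$ with $\gamma$ fixed. Implicit differentiation gives
$$s_z=\frac1J,\qquad\nabla_ys=O(\delta),\qquad s_{zz}=-\frac{\lambda''\omega}{J^3},\qquad\partial_z^2[\lambda(s)]=\frac{\lambda''}{J^3}.$$
All other second derivatives of $s$ and $\lambda(s)$ are $O(1)$. On $\{|z|<\delta\}$ we also have $R,R_y,R_s=O(\delta)$ and $R_\lambda=-L\psi+O(\delta)$.

The $C^1$ norms of the perturbations are therefore at most $C\|\gamma'\|_\infty+O(\delta)$, with $C$ independent of $\gamma$. Moreover,
$$\nabla^2\tilde u=-\frac{\lambda''\omega}{J^3}\,\nabla u_0\otimes\nabla u_0+O(1),\qquad\nabla^2(\tilde f-f_0)=-\frac{\lambda''L\psi}{J^3}\,\nabla u_0\otimes\nabla u_0+O(1).$$
Since $dz=J\,ds$, the $L^1$ norms of these Hessians over $\{|z|<\delta\}$ converge to $\int_\Sigma w^2|\psi|\,\Theta$ and $\int_\Sigma w|L\psi|\,\Theta$, respectively. Here
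$$\Theta(y)=\int\frac{|\gamma''(r)|\,dr}{(1+\gamma'(r)\omega(y))^2}\in\Bigl[\frac49,4\Bigr].$$
Choose first $\|\gamma'\|_\infty$ and then $\delta$ small enough. $\square$

It remains to find level surfaces on which (7.2) holds with arbitrarily small $\varepsilon$.

### 7.2. A smooth datum with a singular level surface

We use a subcalibration, following the idea of [DP]. Assume $0\in\Omega$. Write $x=(x',x'')\in\mathbb R^4\times\mathbb R^{n-4}$, and let $G=O(4)\times O(n-4)$. Put
$$m=n-5\ge3,\qquad a=m|x'|^2,\qquad b=3|x''|^2,\qquad g=\tfrac14\bigl(\beta(a)-b^2\bigr).$$
Here $\beta$ is smooth, equals $a^2$ near $0$, is positive on $(0,a_0)$ and negative beyond $a_0$, and $\beta'(a_0)<0$. We take $a_0$ and $\max\beta$ so small that $E_0=\{g>0\}\Subset\Omega$.

The set $\Gamma^*=\{g=0\}\setminus\{0\}$ is a smooth connected hypersurface on which $\nabla g\ne0$. Near the origin it coincides with the minimal cone $\{a=b\}$.

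Near the origin, $\nabla g=(ma\,x',-3b\,x'')$, and a direct computation gives
$$|\nabla g|^3\operatorname{div}\frac{\nabla g}{|\nabla g|}=3m\,(a-b)\Bigl[(m-3)a^3+3(a-b)^2(a+b)\Bigr]. \tag{7.3}$$
Since $m\ge3$, this has the sign of $g$.

Let $\xi=\theta_1\nabla g/|\nabla g|$. Here $0\le\theta_1\le1$ is a $G$-invariant cutoff, equal to $1$ near $\{g=0\}$ and supported in a small neighbourhood of that set. Let $\theta_2\ge0$ be a radial cutoff, equal to $1$ near $0$ and supported where $\theta_1=1$ and (7.3) holds. Define
$$f_0=g-(1-\theta_2)\operatorname{div}\xi,\qquad u_0=Tf_0 .$$
The function $f_0$ is smooth and $G$-invariant, and $f_0+\operatorname{div}\xi=g+\theta_2\operatorname{div}\xi$ has the sign of $g$.

The field $\xi$ belongs to $W^{1,1}$, has compact support in $\Omega$, and satisfies $|\xi|\le1$. It is the inner unit normal of $E_0$ on $\Gamma^*$. Hence, for every $E$,
$$\mathcal F_0(E)\ge-\int_E(f_0+\operatorname{div}\xi)\ge-\int_{E_0}(f_0+\operatorname{div}\xi)=\mathcal F_0(E_0),$$
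with equality only for $E=E_0$. By (F2), $\{u_0>0\}=E_0$ and $u_0(0)=0$.

*The positive levels are regular.* Let $t>0$, and let $E$ be $\{u_0>t\}$ or $\{u_0\ge t\}$. Since $E\subset E_0$, its images under $G$ also minimize $\mathcal F_t$. They have the same volume as $E$, so (F2) shows that $E$ is $G$-invariant. Also $\Gamma(E)\subset\Omega\setminus\{0\}$.

A tangent cone at $x\in\Gamma(E)$ is invariant under the stabilizer of $x$ and under translations tangent to the orbit $Gx$. There are two cases.

- If $x'\ne0$ and $x''\ne0$, the cone is the product of $\mathbb R^{n-2}$ and a planar minimizing cone. It is therefore a half-space.
- If exactly one of $x',x''$ vanishes, the cone is the product of a linear space and an $O(l)$-invariant minimizing cone in $\mathbb R\times\mathbb R^l$, with $l\ge4$. Off the axis, the boundary of the latter consists of round cones $\{y_0=c|y|\}$. Such a cone is minimal only if $c=0$. Again we get a half-space.

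Thus $\Gamma(E)$ is regular.

By Remark 6.1 and a countable covering, for a.e. $t>0$ the function $u_0$ is smooth with nonzero gradient near $\{u_0=t\}$. Choose such levels $t_j\downarrow0$. Then $\{u_0>t_j\}\to E_0$. By (F4) and the connectedness of $\Gamma^*$, there are components $\Sigma_j$ of $\{u_0=t_j\}$ that converge smoothly to $\Gamma^*$, with multiplicity one, away from the origin.

### 7.3. Amplification near the vertex

Let $w_j,v_j,L_j$ be the objects of §7.1 on $\Sigma_j$. By (7.1) and the maximum principle, $L_j$ is invertible and its inverse preserves positivity. Put
$$\zeta_j=L_j^{-1}(w_j^2)>0,\qquad\rho_j=\sqrt{v_j\zeta_j}.$$

**Lemma 7.2.** *We have $\max_{\Sigma_j}\rho_j\to\infty$.*

*Proof.* We omit the index $j$ in computations. The identity
$$\frac{L\rho}{\rho}=\frac12\Bigl(\frac{Lv}{v}+\frac{L\zeta}{\zeta}\Bigr)+\frac14\Bigl|\nabla\log\frac v\zeta\Bigr|^2$$
shows that $L\rho\ge0$.

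By (7.1), $\Delta v\le Cv$, and hence $\Delta w\ge-Cw$. The mean curvatures of the $\Sigma_j$ are uniformly bounded. The mean value inequality of Michael and Simon [MS] therefore gives $\max w\le C\int w$, with $C$ independent of $j$. Since $L$ is symmetric,
$$\int w=\int vL\zeta=\int\zeta=\int w\rho^2\le C\int w\int\rho^2 .$$
Thus $\int_{\Sigma_j}\rho_j^2\ge c>0$.

Suppose that $\rho_j\le C$ along a subsequence. Then $\int\rho_j\ge c/C$, while $\mathcal H^{n-1}(\Sigma_j\cap B_r)\le Cr^{n-1}$. A further subsequence therefore converges locally weakly to a bounded function $\rho\ge0$ on $\Gamma^*$ which is not identically zero. It satisfies
$$-\Delta\rho\ge\bigl(|A|^2-\partial_\nu f_0\bigr)\rho$$
in the sense of distributions. Since $\Gamma^*$ is connected, the strong maximum principle gives $\rho>0$ a.e.

Near the vertex, $|A|^2=(n-2)/r^2$ with $r=|x|$. So $-\Delta\rho\ge\rho/r^2$ for small $r$. The mean $\bar\rho(r)$ of $\rho$ over $\Gamma^*\cap\partial B_r$ is positive and bounded, and
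$$(r^{n-2}\bar\rho')'\le-r^{n-4}\bar\rho .$$
The function $r^{n-2}\bar\rho'$ is nonincreasing. Its limit at $0$ must vanish, since $\bar\rho$ is bounded. Hence $\bar\rho$ is nonincreasing, and $\bar\rho\ge c'>0$ near $0$. Integrating the inequality now gives $\bar\rho'\le-c'/((n-3)r)$. This contradicts the boundedness of $\bar\rho$. $\square$

Take a smooth $\chi_j\ge0$, not identically zero, supported where $\rho_j^2\ge\frac12\max\rho_j^2$. Let $\psi_j=L_j^{-1}\chi_j\ge0$. Then
$$\int w_j^2\psi_j=\int\zeta_j\chi_j=\int\rho_j^2\,w_j\chi_j\ge\tfrac12\max\rho_j^2\int w_j|L_j\psi_j| .$$
After normalizing $\psi_j$ and passing to a subsequence, (7.2) holds on $\Sigma_j$ with $\varepsilon=2^{-j}$.

### 7.4. Conclusion

Apply Lemma 7.1 in pairwise disjoint neighbourhoods $W_j\subset E_0$ of the $\Sigma_j$. Set
$$u=u_0+\sum_j(\tilde u_j-u_0),\qquad f=f_0+\sum_j(\tilde f_j-f_0).$$
The first series converges in $C^1$, and the second in $C^1\cap W^{2,1}$.

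Let $\sigma_0$ be a field as in (F3) for $u_0$. Define $\sigma=\nabla\tilde u_j/|\nabla\tilde u_j|$ on $W_j$, and $\sigma=\sigma_0$ elsewhere. On $W_j$, the field $\sigma-\sigma_0$ is smooth and compactly supported, with divergence $(\tilde u_j-u_0)-(\tilde f_j-f_0)$. By dominated convergence, $(u,f,\sigma)$ satisfies (F3). So $u=Tf$.

Finally, $E_0\Subset\Omega$ and $|D^2u|(E_0)\ge\sum_j\frac13=\infty$. $\square$

## 8. Proof of Theorem 3

### Part (a)

Assume $\overline B_r(0)\subset\Omega$, and put $t_0=(n-1)/r$ and $x_0=re_n$. For $t$ near $t_0$, consider the sphere of radius $(n-1)/t$ whose top point is $(r+t-t_0)e_n$. These spheres foliate a neighbourhood of $x_0$, so they define a smooth function $t(x)$ there.

Patch $t(x)-t_0$ with $|x|-r$ by a partition of unity. This gives a smooth function $d$ on a thin shell around $\partial B_r$. It vanishes on $\partial B_r$, has positive radial derivative, and equals $t(x)-t_0$ near $x_0$.

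Let $\beta$ be smooth and nondecreasing, equal to the identity near $0$, with $\beta'$ supported near $0$. Put $u_0=t_0+\beta(d)$, extended by constants outside the shell. Put $\sigma_0=\theta\nabla d/|\nabla d|$, where $0\le\theta\le1$ is a cutoff in the shell equal to $1$ on $\operatorname{spt}\nabla u_0$.

By (F3), $u_0=Tf_0$ for the smooth function $f_0=u_0-\operatorname{div}\sigma_0$. Near $x_0$, the level $\{u_0=t\}$ has mean curvature $t$, so $f_0=0$ there.

Let $\gamma\in C^1(\mathbb R)$ have small $C^1$ norm and support very close to $t_0$. Then
$$\Phi(x)=x+\gamma(u_0(x))\,e_n$$
is a $C^1$ diffeomorphism of $\overline\Omega$ that translates each level set of $u_0$. Put $u=u_0\circ\Phi^{-1}$ and $f=f_0\circ\Phi^{-1}$.

Translations preserve normals and mean curvature. So if $\gamma$ is smooth, $\sigma_0\circ\Phi^{-1}$ satisfies (F3), and $u=Tf$. By approximation and (F1), $u=Tf$ also for $\gamma\in C^1$.

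The function $f$ is $C^1$ and vanishes near $\Phi(x_0)$. Near $x_0$,
$$\frac1{(\partial_nu)\circ\Phi}=\frac1{\partial_nu_0}+\gamma'(u_0).$$
Choose $\gamma$ so that $\gamma'$ has infinite variation in every neighbourhood of $t_0$. Then $\partial_nu$ is not $BV$ in any neighbourhood of $\Phi(x_0)$. $\square$

### Part (b)

First let $f$ be smooth. As in [P], let $u_\varepsilon$ minimize $\int F_\varepsilon(\nabla u)+\frac12|u-f|^2$, where
$$F_\varepsilon(\xi)=\tfrac\varepsilon2|\xi|^2+\sqrt{\varepsilon+|\xi|^2}.$$
By [P], the functions $u_\varepsilon$ are smooth, uniformly Lipschitz, and converge uniformly to $u$.

Put $w=|\nabla u_\varepsilon|$ and $Q=D^2F_\varepsilon(\nabla u_\varepsilon)$, so that $0<Q\le(\varepsilon+1/w)I$. The derivatives $u_k=\partial_ku_\varepsilon$ solve
$$-\operatorname{div}(Q\nabla u_k)+u_k=\partial_kf .$$

Let $\theta\ge0$ be locally Lipschitz, zero on an interval $[0,K]$ with $K>0$, and smooth with $\theta'>0$ beyond $K$. Since $\sum_kQ\nabla u_k\cdot\nabla u_k\ge Q\nabla w\cdot\nabla w$, we have
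$$\sum_kQ\nabla u_k\cdot\nabla\bigl(\theta(w)u_k/w\bigr)\ge\theta'(w)\,Q\nabla w\cdot\nabla w .$$
Test the equations with $\eta^2\theta(w)u_k/w$, where $\eta\in C^1_c(V)$, and sum over $k$. The cross term is $2\eta\,\theta(w)\,Q\nabla w\cdot\nabla\eta$. Young's inequality gives
$$\int\eta^2\theta(w)\,w\le\int\eta^2\theta(w)|\nabla f|+\int_{\{w>K\}}\frac{\theta(w)^2}{\theta'(w)}\Bigl(\varepsilon+\frac1w\Bigr)|\nabla\eta|^2. \tag{8.1}$$

*The singular part.* Take $\theta=(1-K/w)_+$, so that $\theta^2/\theta'\le w^2/K$. Comparing the energy of $u_\varepsilon$ with that of $0$ gives $\int(w+\varepsilon w^2)\le\|f\|_2^2+2\sqrt\varepsilon|\Omega|$. Let $\varepsilon\to0$ in (8.1). By lower semicontinuity of convex functionals of measures [AFP, §2.6],
$$\int\eta^2(|\nabla u|-K)_+\,dx+\int\eta^2\,d|D^su|\le\int\eta^2\,d|Df|+\frac{\|\nabla\eta\|_\infty^2\|f\|_2^2}{K}.$$
By mollification of $f$, (F1) and the same semicontinuity, this inequality extends to all $f\in L^2(\Omega)\cap BV(V)$.

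Letting $K\to\infty$ gives $|D^su|\le|Df|$ on $V$. Since $|D^su|$ is singular, it follows that $|D^su|\le|D^sf|$. This also proves the Sobolev assertion for $p=1$.

*The case $p>1$.* Take $\theta=(w^{p-1}-1)_+$, so that $\theta^2/\theta'\le w^p/(p-1)$. Take $\eta=\chi^p$, with a cutoff $0\le\chi\le1$ in $C_c^\infty(V)$. For smooth $f$, (8.1) gives
$$\int(\chi^2w)^p\le\int\chi^2w+\int(\chi^2w)^{p-1}\bigl(\chi^2|\nabla f|+C\bigr)+C\varepsilon\|w\|_\infty^p,$$
where $C=C(p,\chi)$. Apply Young's inequality and let $\varepsilon\to0$. We obtain
$$\|\chi^2\nabla u\|_p\le C\bigl(1+\|\chi^2\nabla f\|_p\bigr).$$
Mollification of $f$ and (F1) complete the proof. $\square$
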